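\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\wt{\widetilde}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathcal A}
\def\O{\mathcal O}
\def\H{\mathcal H}
\def\P{\mathcal P}
\def\RR{\mathcal R}
\def\DD{\mathfrak D}
\def\ee{\mathfrak e}
\def\cc{\mathfrak c}
\def\1{\mathbf 1}
\def\eps{\varepsilon}
\def\kk{\varkappa}
\def\Dom{\mathrm{Dom}\,}
\def\Ran{\mathrm{Ran}\,}
\def\Re{\mathrm{Re}\,}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ls{\lesssim}
\newcommand{\hd}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Homogenization of the Neumann problem for hyperbolic systems]
{Homogenization of the Neumann problem for hyperbolic systems with periodic coefficients:
the exact order of the error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a bounded domain $\O\subset\R^d$, $d\ge 2$, of class $C^{1,1}$ we consider the wave equation
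generated by a matrix elliptic operator with bounded measurable $\eps$-periodic coefficients.
We ask how smooth the initial data must be for the homogenization error in $L_2(\O)$ to be $O(\eps)$.
For the acoustics operator with the Neumann condition, $5/3$ derivatives suffice.
For the Dirichlet condition $3/2$ derivatives suffice, as in $\R^d$.
The exponent $5/3$ is exact in every smooth domain and for every medium whose effective matrix
differs from the harmonic mean: on a fixed time interval, the error on waves of frequency at most $\omega$
is bounded above and below by multiples of $\min\{1,\eps\omega^{5/3}\}$.
For systems with a nondegenerate Rayleigh wave the exact order is $\min\{1,\eps\omega^2\}$.
We also find the exact order of the resolvent error near the spectrum,
an approximation with corrector in $H^1(\O)$, and improved estimates for high eigenvalues.
\end{abstract}

\maketitle

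\section*{Introduction}

We study waves in a bounded periodic medium with small period $\eps$, and determine the range of
frequencies in which the homogenized equation describes them.
General references on homogenization are [BeLPa] and [ZhKO].

\hd{0.1. Operator error estimates for elliptic problems.}
For the operators
$$
\A_\eps=b(D)^*g(x/\eps)b(D)
\eqno(0.1)
$$
in $L_2(\R^d;\C^n)$ (see \S 1), Birman and Suslina [BSu1] showed that the resolvent differs from the
resolvent of the effective operator $\A^0=b(D)^*g^0b(D)$ by $O(\eps)$ in the operator norm.
Estimates in a bounded domain $\O$ were studied by Zhikov and Pastukhova [ZhPas], Griso [Gr], and
Kenig, Lin and Shen [KeLiS1]. For the whole class (0.1) and $\partial\O\in C^{1,1}$, Suslina proved that
$$
\|(\A_{\flat,\eps}+\lambda I)^{-1}-(\A^0_\flat+\lambda I)^{-1}\|_{L_2(\O)\to L_2(\O)}\le C\eps ,
\eqno(0.2)
$$
both for the Neumann condition ($\flat=N$, [Su1]) and for the Dirichlet condition ($\flat=D$, [Su2]).
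The dependence on the spectral parameter was traced in [Su3]. The paper [Su1] is our starting point.

\hd{0.2. Hyperbolic equations in $\R^d$.}
For the wave equation the error grows with the frequency, and the question is to find the smallest $s$ for which
$$
\|\cos(t\A_\eps^{1/2})-\cos(t(\A^0)^{1/2})\|_{H^s\to L_2}\le C(t)\eps .
\eqno(0.3)
$$
In $\R^d$ the answer is known. Estimate (0.3) always holds with $s=2$, see [BSu3].
Dorodnyi and Suslina [DSu1,2] showed that it holds with $s=3/2$ if a certain cubic symbol $\mathcal N$ vanishes,
and that in general neither exponent can be lowered.
The symbol $\mathcal N$ vanishes for the \textit{acoustics operator} $-\mathrm{div}\,g(x/\eps)\nabla$
with a real symmetric matrix $g$.

\hd{0.3. High frequencies in a bounded domain.}
Here the Floquet--Bloch theory is not available, and less was known.
For the Dirichlet problem, analogs of (0.3) were obtained by Meshkova [M1,2] and by Lin and Shen [LiS];
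they require $s\ge2$. We know of no such estimates for the Neumann problem.
For the Dirichlet eigenvalues, the bound
$$
|\lambda_{\eps,j}-\lambda_{0,j}|\le C\eps\lambda_{0,j}^{3/2}
\eqno(0.4)
$$
was proved in [KeLiS2]. The term of order $\eps$ in the expansion of a \textit{fixed} eigenvalue
involves a boundary layer; see [MoV], [SZ], [Z].
Recently Huang and Zhuge [HZ] estimated the boundary fluxes of Dirichlet spectral clusters for
$\lambda\le c\eps^{-4/3}$; see also [GWW].

\hd{0.4. Main results.}
Let $\H^r=\Dom(\A^0_\flat)^{r/2}$ be the Sobolev scale adapted to the boundary condition,
and let $\P_\omega$ be the spectral projection of $\A^0_\flat$ for the interval $[0,\omega^2]$. Put
$$
W_\eps(t)=\cos(t\A_{\flat,\eps}^{1/2})-\cos(t(\A^0_\flat)^{1/2}).
$$
In the elliptic estimate (0.2) the boundary does not affect the result. We show that the same is true for
waves under the Dirichlet condition: if $\mathcal N=0$, then (0.3) holds in $\O$ with $s=3/2$.
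\textit{Under the Neumann condition this is false.} For the acoustics operator we prove that
$$
\|W_\eps(t)\|_{\H^{5/3}\to L_2(\O)}\le C(1+|t|)\eps .
\eqno(0.5)
$$
Moreover, let $\partial\O$ be smooth and let $g^0$ differ from the harmonic mean $\underline g$.
Then for every $T>0$ and $r\ge0$, for small $\eps$ and large $\omega$,
$$
\sup_{|t|\le T}\|W_\eps(t)\P_\omega\|\asymp\min\{1,\eps\omega^{5/3}\},\qquad
\sup_{|t|\le T}\|W_\eps(t)\|_{\H^r\to L_2}\asymp\eps^{\min\{1,3r/5\}} .
\eqno(0.6)
$$
Relations (0.6) are the principal result. They involve no assumption on the shape of $\O$ or on the
smoothness of $g$. The condition $g^0\ne\underline g$ is necessary, since for $g^0=\underline g$
the exponent $3/2$ is admissible. Thus the homogenized Neumann problem is valid precisely for
$\omega\ll\eps^{-3/5}$, whereas in $\R^d$ and in the Dirichlet problem it is valid for $\omega\ll\eps^{-2/3}$.
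For initial displacements in $H^1(\O)$ the exact rate is $\eps^{3/5}$.

For general systems with the Neumann condition, $s=2$ is admissible. If the effective system has a
nondegenerate Rayleigh wave, the error has the exact order $\min\{1,\eps\omega^2\}$, even when $\mathcal N=0$.
This covers elasticity with an isotropic effective tensor $g^0\ne\underline g$.

For the eigenvalues of the acoustics operator we obtain
$$
|\lambda_{\eps,j}-\lambda_{0,j}|\le C(\eps\lambda_{0,j}^{p}+\eps^2\lambda_{0,j}^2),
\qquad p=1\ \ (\flat=D),\qquad p=4/3\ \ (\flat=N).
$$
This is better than (0.4) in the whole range $1\ll\lambda_{0,j}\ll\eps^{-2}$.

\hd{0.5. The method.}
We compare the two resolvents at the point $-h^{-2}$, where $h$ is the wavelength.
The $H^1$-estimate for the first order approximation is obtained as in [ZhPas] and [Su1].
Inserting it in a classical variational identity, we find that the difference of the resolvents is dominated,
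up to $(\eps/h)^2$, by a quadratic form on $\partial\O$ (if $\mathcal N=0$).
We show that this form is small on the spectral clusters of both operators, and then treat it as a smooth
perturbation in the sense of Kato [Ka]. The exponent $5/3$ comes from Tataru's bound [Ta] for the boundary values
of Neumann waves; we include a short proof of the version that we need.

The lower estimates rest on two observations. The energy of the Neumann boundary layer enters the error with a
definite sign, so one test function bounds it from below and no boundary layer problem has to be solved.
Near an irrational normal, the only competing term is odd under the reflection $x\mapsto-x$,
so it has the favorable sign on one of two opposite sides of $\O$.
On that side we place a whispering gallery wave or a Rayleigh wave. The asymptotic constructions
of these waves are classical, see [BaBu] and [Tay].

\hd{0.6. Plan of the paper.}
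The operators are introduced in \S 1, and \S 2 contains auxiliary statements.
The main results are formulated in \S 3. In \S 4 the difference of the resolvents is analyzed.
The upper estimates are proved in \S 5 and the lower estimates in \S 6.

\hd{0.7. Notation.}
By $(\cdot,\cdot)$ and $\|\cdot\|$ we denote the inner product and the norm in $L_2(\O)$; the latter symbol is
also used for the operator norm. The norm in $L_2(\partial\O)$ is $\|\cdot\|_\partial$, and
$\langle\cdot,\cdot\rangle$ is the inner product in $\C^n$. The outer unit normal is $\nu$, and
$\rho(x)=\mathrm{dist}(x,\partial\O)$. ``Smooth'' means $C^\infty$.
We write $X\ls Y$ if $X\le CY$ with $C$ independent of $\eps$, $h$, $\omega$, $t$ and of the functions
being estimated, and $X\asymp Y$ if $X\ls Y\ls X$. Always $0<\eps\le1$.

\section*{\S 1. The class of operators. Preliminaries}

\noindent\textbf{1.1. The differential expression.}
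Let $\Gamma\subset\R^d$, $d\ge2$, be a lattice with cell $\Omega$. Let $\wt\Gamma$ be the dual lattice,
and let $2r_0$ be the smallest length of its nonzero vectors.
For a $\Gamma$-periodic function $\phi$ we put $\phi^\eps(x)=\phi(x/\eps)$, and denote by $\phi_k$,
$k\in\wt\Gamma$, its Fourier coefficients.

Let $b(\xi)=\sum_l b_l\xi_l$ be an $(m\times n)$-matrix of rank $n$ for all real $\xi\ne0$, and let
$B=\sum_lb_l\partial_l$. Let $g$ be a measurable $\Gamma$-periodic positive Hermitian $(m\times m)$-matrix-valued
function with $g,g^{-1}\in L_\infty$. The expression (0.1) equals $B^*g^\eps B$.
For the acoustics operator, $n=1$, $B=\nabla$, and $g$ is real.

\hd{1.2. Effective characteristics.}
Let $\Lambda\in H^1_{\rm loc}$ be the periodic $(n\times m)$-matrix solution of $B^*g(B\Lambda+\1)=0$ with zero mean.
Put
$$
\wt g=g(B\Lambda+\1),\quad g^0=|\Omega|^{-1}\int_\Omega\wt g\,dx,\quad
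\underline g=\Bigl(|\Omega|^{-1}\int_\Omega g^{-1}dx\Bigr)^{-1},
$$
$$
f=\wt g-g^0,\qquad \beta=\wt g^{\,*}(B\Lambda+\1)-g^0,\qquad
c_l=|\Omega|^{-1}\int_\Omega\wt g^{\,*}b_l\Lambda\,dx .
$$
The effective matrix $g^0$ is positive definite. The functions $f\in L_2(\Omega)$ and $\beta\in L_1(\Omega)$
have zero mean, and $B^*f=0$. Next,
$$
g^0=\underline g\quad\Longleftrightarrow\quad f=0 .
\eqno(1.1)
$$
For the direct implication see [Su1, Subsection 1.7]. The converse follows by averaging the identity
$g^{-1}g^0=B\Lambda+\1$.

Up to a constant factor, the cubic symbol of [BSu2] and [DSu1] is
$$
\mathcal N(\xi)=\sum_l\xi_l\,b(\xi)^*(c_l-c_l^*)b(\xi),\qquad \xi\in\R^d .
$$
It vanishes for the acoustics operator, because then the $c_l$ are real.
It also vanishes for any system with $g(-x)=g(x)$, because then $\Lambda$ is odd, $\wt g$ is even, and $c_l=0$.

\hd{1.3. The boundary value problems.}
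Let $\O$ be a bounded domain of class $C^{1,1}$. For the Dirichlet problem put $\DD=H^1_0(\O;\C^n)$.
For the Neumann problem put $\DD=H^1(\O;\C^n)$ and assume, as in [Su1], that $b(\xi)$ has rank $n$ for all
\textit{complex} $\xi\ne0$. From now on we omit the index $\flat$. By $\A_\eps$ and $\A^0$ we denote the operators
in $L_2(\O;\C^n)$ generated by the forms
$$
a_\eps[u,v]=(g^\eps Bu,Bv),\qquad a_0[u,v]=(g^0Bu,Bv)
$$
on $\DD$. We put $L_\eps=\A_\eps^{1/2}$, $L_0=(\A^0)^{1/2}$, $\P_\omega=\1_{[0,\omega]}(L_0)$, and
$\|u\|_{\H^r}=\|(I+L_0)^ru\|$. Thus $\H^1=\DD$.

We use the following standard facts; see [Su1, \S\S 2, 9] and [McL, Chapter 4].
On $\DD$ we have $\|\nabla u\|\ls\|Bu\|+\|u\|$. The operators $\A_\eps$ and $\A^0$ have a common
finite-dimensional kernel $Z$, and $\|u\|_{H^1}\ls\|Bu\|$ for $u\in\DD\cap Z^\perp$.
For $u\in\Dom\A^0$ we have $\|u\|_{H^2}\ls\|\A^0u\|+\|u\|$. If $\partial\O$ is smooth, then also
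$\|u\|_{H^3}\ls\|\A^0u\|_{H^1}+\|u\|$.

\hd{1.4. The scale $h$.}
Fix $h_0\ge1$ so that the nonzero spectra of $L_0$ and of all $L_\eps$ lie in $[h_0^{-1},\infty)$.
Unless stated otherwise, $\eps\le h\le h_0$. We put
$$
\delta=\eps/h\le1,\qquad \|u\|_{j,h}^2=\sum_{i\le j}\|h^i\nabla^iu\|^2,\qquad
q_\eps[u,v]=h^2a_\eps[u,v]+(u,v),
$$
$$
G_\eps=(h^2\A_\eps+I)^{-1},\qquad G_0=(h^2\A^0+I)^{-1},\qquad E=G_\eps-G_0 .
$$
The form $q_0$ is defined in the same way as $q_\eps$. On $\DD$ both forms are equivalent to $\|u\|_{1,h}^2$.
By Subsection 1.3,
$$
\|G_\eps F\|_{1,h}+\|G_0F\|_{2,h}\ls\|F\|;\qquad
\|G_0F\|_{3,h}\ls\|F\|_{1,h}\ \ \text{if $\partial\O$ is smooth}.
\eqno(1.2)
$$
The trace inequality takes the form $\|u\|_\partial\ls h^{-1/2}\|u\|_{1,h}$.

We fix an extension operator $u\mapsto\wt u$ that is bounded from $H^j(\O)$ to $H^j(\R^d)$ for $0\le j\le3$.
Norms of expressions containing an extension are taken over $\R^d$.
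The inner product $(\cdot,\cdot)$ is always taken over $\O$.

\section*{\S 2. Auxiliary statements}

\noindent\textbf{2.1. The boundary weight and the smoothing operator.}
Put
$$
w=(1+\rho/\eps)^{-2},\qquad \theta=(1-\rho/\eps)_+ .
$$
In this subsection the volume norms are taken over $\R^d$.

\hd{Lemma 2.1.} \textit{For $\phi\in H^1(\R^d)$ we have}
$$
\|w\phi\|\ls\eps^{1/2}\|\phi\|_\partial+\eps\|\phi\|_{H^1}\ls\delta^{1/2}\|\phi\|_{1,h}.
\eqno(2.1)
$$

\hd{Proof.} In a fixed tubular neighborhood of $\partial\O$, on the normal segment through $y\in\partial\O$,
we have $|\phi|^2\le2|\phi(y)|^2+2\rho\int|\nabla\phi|^2d\rho$. Multiply by $w^2$, integrate, and use
$\int w^2d\rho\ls\eps$ and $\int\rho w^2d\rho\ls\eps^2$. Outside this neighborhood $w\ls\eps$.
The second inequality follows from the trace inequality. $\ \bullet$

\smallskip
Fix $\varpi\in C_0^\infty(\{|\xi|<r_0/2\})$ equal to $1$ near zero, and let $\Pi=\varpi(\eps D)$.
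Then $\|(I-\Pi)\phi\|\ls\eps^j\|\nabla^j\phi\|$ for $j=0,1,2$.

\hd{Lemma 2.2.} \textit{Let $\mathfrak f\in L_1(\Omega)$ be periodic, and let $\phi,\psi\in L_2(\R^d)$. Then}
$$
\int_{\R^d}|\mathfrak f^\eps||\Pi\phi|^2\ls\|\mathfrak f\|_{L_1}\|\phi\|^2,\qquad
\int_{\R^d}w^2|\mathfrak f^\eps||\Pi\phi|^2\ls\|\mathfrak f\|_{L_1}\|w\phi\|^2,
\eqno(2.2)
$$
\textit{and the same is true with $\eps\partial_l\Pi$ in place of $\Pi$. If $\mathfrak f$ has zero mean, then}
$$
\Bigl|\int_\O\mathfrak f^\eps\,\Pi\phi\,\overline{\Pi\psi}\,dx\Bigr|\ls\|\mathfrak f\|_{L_1}\|w\phi\|\,\|w\psi\| .
\eqno(2.3)
$$

\hd{Proof.} The operators $\Pi$ and $\eps\partial_l\Pi$ are convolutions with kernels
$\mathcal K_\eps=\eps^{-d}\mathcal K(\cdot/\eps)$, where $\mathcal K$ is a Schwartz function. We have
$|\mathcal K_\eps*\phi|^2\ls|\mathcal K_\eps|*|\phi|^2$, $w(x)\le(1+|x-y|/\eps)^2w(y)$, and
$$
\int|\mathfrak f^\eps(x)|\,|\mathcal K_\eps(x-y)|\,(1+|x-y|/\eps)^4dx\ls\|\mathfrak f\|_{L_1}.
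$$
This gives (2.2). Next, $(\Pi\1_\O)\,\Pi\phi\,\overline{\Pi\psi}$ is a Schwartz function whose Fourier transform is
supported in $\{|\xi|<2r_0/\eps\}$. If $\mathfrak f$ has zero mean, its integral against $\mathfrak f^\eps$ vanishes.
So in (2.3) the indicator $\1_\O$ can be replaced by $\1_\O-\Pi\1_\O$.
Since $\int\mathcal K=1$, this difference is $O(w^2)$, and (2.3) follows from (2.2). $\ \bullet$

\hd{2.2. The cubic form.} For $u,v\in H^2(\O;\C^n)$ put
$$
\cc[u,v]=\sum_l\bigl((c_l\partial_lBu,Bv)+(Bu,c_l\partial_lBv)\bigr).
$$

\hd{Lemma 2.3.} \textit{If $\mathcal N=0$, then
$\cc[u,v]=\int_{\partial\O}\mathfrak l(\nu;\nabla u,\nabla v)\,dS$, where $\mathfrak l$ has constant coefficients,
is linear in $\nu$, and is sesquilinear in the other two arguments.}

\hd{Proof.} Write $\equiv$ for equality modulo such boundary integrals. Integration by parts gives
$$
\cc[u,v]\equiv\sum_{i,j,l}\bigl(b_i^*(c_l-c_l^*)b_j\partial_j\partial_lu,\partial_iv\bigr).
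$$
For a constant matrix $A$ we have
$(A\partial_j\partial_lu,\partial_iv)\equiv-(A\partial_ju,\partial_l\partial_iv)\equiv(A\partial_j\partial_iu,\partial_lv)$.
Hence the coefficients can be symmetrized in $i,j,l$. The symmetrized coefficients are those of $\mathcal N$. $\ \bullet$

\hd{2.3. Boundary values of quasimodes of $\A^0$.} We put
$$
(\alpha,\kk_0)=
\begin{cases}
(1,\,h)&\text{for the Dirichlet problem},\\
(1/2,\,h^{2/3})&\text{for the acoustic Neumann problem}.
\end{cases}
\eqno(2.4)
$$

\hd{Lemma 2.4.} \textit{Fix $C_0>0$. In either case} (2.4), \textit{let $0\le\lambda\le C_0$ and
$\kk_0\le\kk\le C_0$. If $u\in\Dom\A^0$ and $\|(h^2\A^0-\lambda)u\|\le C_0\kk\|u\|$, then}
$$
\|h\nabla u\|_\partial^2\ls h^{-1}\kk^\alpha\|u\|^2 .
$$

\hd{Proof.} Clearly $\|u\|_{1,h}\ls\|u\|$. Extend $\nu$ to a Lipschitz field in $\O$ and put
$\partial_\nu=\nu\cdot\nabla$. Green's formula gives the Rellich identity
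$$
2\Re((h^2\A^0-\lambda)u,\partial_\nu u)
=\int_{\partial\O}\bigl(\pm h^2\langle g^0Bu,Bu\rangle-\lambda|u|^2\bigr)dS+O(\|u\|_{1,h}^2),
$$
with plus for the Neumann condition and minus for the Dirichlet condition.
The left-hand side is $O(\kk h^{-1}\|u\|^2)$. In the Dirichlet case $u=0$ and $|Bu|\asymp|\nabla u|$ on $\partial\O$,
and the lemma follows. In the Neumann case it remains to show that $\|u\|_\partial^2\ls h^{-1}\kk^{1/2}\|u\|^2$.

After a linear change of variables, $g^0=\1$. Let $\ell=ch\kk^{-1/2}$ with a small fixed $c>0$.
Then $h\ls\ell\ls\kk$. For $0\le\rho\le\ell$ we use the bi-Lipschitz coordinates $x=y-\rho\nu(y)$, $y\in\partial\O$.
In them the Euclidean metric differs from the product metric by $O(\ell)$.
Therefore, for every $\eta\in H^1(\O)$ supported in $\{\rho\le\ell\}$,
$$
\Bigl|\iint\bigl(\partial_\rho u\,\partial_\rho\bar\eta+\nabla_yu\cdot\nabla_y\bar\eta-\lambda h^{-2}u\bar\eta\bigr)dS\,d\rho\Bigr|
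\ls\frac{\kk+\ell}{h^2}\|u\|\|\eta\|_{1,h}\ls\ell^{-2}\|u\|\|\eta\|_{1,h}.
\eqno(2.5)
$$
Let $\{e_j\}$ be an orthonormal eigenbasis of the Laplace--Beltrami operator on $\partial\O$, with eigenvalues
$m_j\ge0$. Write $u=\sum u_j(\rho)e_j(y)$ and $k_j^2=\lambda h^{-2}-m_j$. Put
$$
\psi_j(\rho)=\chi(\rho/\ell)\cdot
\begin{cases}
k_j^{-1}\sin k_j\rho,& k_j^2\ge-\ell^{-2},\\
-|k_j|^{-1}e^{-|k_j|\rho},& k_j^2<-\ell^{-2},
\end{cases}
$$
where $\chi\in C_0^\infty(-1,1)$ is real and equal to $1$ near zero. These functions are real, $\psi_j'(0)=1$, and
$$
(1+h\sqrt{m_j})|\psi_j|\ls\ell,\qquad|\psi_j'|\ls1,\qquad|\psi_j''+k_j^2\psi_j|\ls\ell^{-1}.
$$
Take $\eta=\sum_{j\le J}u_j(0)\psi_je_j$, and put $X^2=\sum_{j\le J}|u_j(0)|^2$.
Then $\|\eta\|_{1,h}\ls\ell^{3/2}X$, and the integral in (2.5) equals
$$
-X^2-\sum_{j\le J}\overline{u_j(0)}\int_0^\ell u_j(\psi_j''+k_j^2\psi_j)\,d\rho=-X^2+O(\ell^{-1/2}X\|u\|).
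$$
Hence $X\ls\ell^{-1/2}\|u\|$. It remains to let $J\to\infty$. $\ \bullet$

\section*{\S 3. Homogenization of the hyperbolic problem: main results}

\noindent\textbf{3.1. Upper estimates.}
The assumptions of \S 1 are in force. We distinguish four cases, and associate with each of them a function
$\ee(\omega)$ and an exponent $s$.
$$
\begin{array}{cl|l|c}
&&\ee(\omega)&s\\ \hline
\text{(a)}&\text{any system, either boundary condition}&\eps\omega^2&2\\
\text{(b)}&\text{acoustics operator, Neumann condition}&\eps\omega^{5/3}+\eps^2\omega^3&5/3\\
\text{(c)}&\mathcal N=0,\ \text{Dirichlet condition}&\eps\omega+\eps^2\omega^3&3/2\\
\text{(d)}&g^0=\underline g,\ \text{Neumann condition, smooth }\partial\O&\eps^2\omega^3&3/2
\end{array}
$$
Let $u_\eps(t)=\cos(tL_\eps)\phi+L_\eps^{-1}\sin(tL_\eps)\psi$ be the solution of the problem
$$
\partial_t^2u_\eps+\A_\eps u_\eps=0,\qquad u_\eps(0)=\phi,\quad\partial_tu_\eps(0)=\psi .
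$$
Let $u_0(t)$ be the solution of the homogenized problem with the same data.

\hd{Theorem 3.1.} \textit{In each of the cases} (a)--(d), \textit{for $t\in\R$ we have}
$$
\|u_\eps(t)-u_0(t)\|\le C(1+|t|)\,\eps\,\bigl(\|\phi\|_{\H^s}+\|\psi\|_{\H^{s-1}}\bigr).
\eqno(3.1)
$$
\textit{In operator terms, for $\omega\ge1$,}
$$
\|e^{-itL_\eps}-e^{-itL_0}\|_{\H^s\to L_2}\le C(1+|t|)\eps,
\eqno(3.2)
$$
$$
\|(e^{-itL_\eps}-e^{-itL_0})\P_\omega\|\le C\bigl(\eps\omega+(1+|t|)\ee(\omega)\bigr).
\eqno(3.3)
$$
\textit{The constants depend only on $b$, $g$, $\Gamma$ and $\O$.}

\smallskip
Case (a) is the simplest one. It uses only a resolvent estimate contained in [Su3], and for the Dirichlet
condition (3.1) with $s=2$ is known [M2].

\hd{3.2. The exact order of the error.}
The next condition says that the effective system has a surface wave whose microscopic flux through the boundary
does not vanish.

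\hd{Condition 3.2.} \textit{There exist a unit vector $\nu\in\R^d$ and a real vector $\xi\perp\nu$ with the following
property. The operator in $L_2(\R_+;\C^n)$ generated by the form
$$
\int_0^\infty\langle g^0\Psi,\Psi\rangle\,d\tau,\qquad \Psi=ib(\xi)\psi-b(\nu)\psi',\quad\psi\in H^1(\R_+;\C^n),
$$
has a simple positive eigenvalue below its essential spectrum, and for the corresponding eigenfunction
the periodic function $b(\nu)^*f(\cdot)\Psi(0)$ is not identically zero.}

\hd{Theorem 3.3.} \textit{Consider the Neumann problem in a bounded domain with smooth boundary.
Suppose that one of the following holds}:

$1^\circ$. \textit{$\A_\eps$ is the acoustics operator, $g^0\ne\underline g$, and $s=5/3$};

$2^\circ$. \textit{Condition} 3.2 \textit{is satisfied, and $s=2$.}

\noindent\textit{Then for every $T>0$ there exist $c,C,\eps_0,\omega_0>0$ such that}
$$
c\min\{1,\eps\omega^s\}\le\sup_{|t|\le T}\|(\cos tL_\eps-\cos tL_0)\P_\omega\|\le C\min\{1,\eps\omega^s\}
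\eqno(3.4)
$$
\textit{for all $\eps\le\eps_0$ and $\omega\ge\omega_0$. For every $r\ge0$,}
$$
\sup_{|t|\le T}\|\cos tL_\eps-\cos tL_0\|_{\H^r\to L_2}\asymp\eps^{\min\{1,r/s\}},\qquad\eps\le\eps_0 .
\eqno(3.5)
$$

\hd{Proposition 3.4.} \textit{Let $B$ be the symmetric gradient, $n=d$, and let $g^0$ be an isotropic
elasticity tensor. Then Condition} 3.2 \textit{holds if and only if $g^0\ne\underline g$.}

\hd{3.3. The resolvent, the eigenvalues, and the energy norm.}
Put $\RR(\lambda)=(\A_\eps-\lambda)^{-1}-(\A^0-\lambda)^{-1}$. The first statement extends (0.2) to
points close to the spectrum.

\hd{Theorem 3.5.} \textit{In each of the cases} (a)--(d),
$$
\|\RR((\omega+i)^2)\|\le C\eps\omega^{s-1},\qquad\omega\ge1 .
$$
\textit{Under the assumptions of Theorem} 3.3 \textit{this norm is also at least $c\eps\omega^{s-1}$,
provided that $\omega$ is sufficiently large and $\eps\omega^s$ is sufficiently small.}

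\hd{Theorem 3.6.} \textit{Let $\lambda_{\eps,j}$ and $\lambda_{0,j}$ be the eigenvalues of $\A_\eps$ and $\A^0$,
in nondecreasing order with multiplicities. In each of the cases} (a)--(d), \textit{for all $j$ and $\eps$,}
$$
|\lambda_{\eps,j}-\lambda_{0,j}|\le C\lambda_{0,j}^{1/2}\,\ee(\lambda_{0,j}^{1/2}).
$$

\hd{Theorem 3.7.} \textit{Let $\phi=0$ and $\psi\in\H^{s/2}\cap Z^\perp$. In each of the cases} (a)--(d),
$$
\|u_\eps(t)-u_0(t)-\eps\Lambda^\eps\Pi B\wt u_0(t)\|_{H^1(\O)}\le C(1+|t|)^{1/2}\eps^{1/2}\|\psi\|_{\H^{s/2}} .
$$

\smallskip
We do not claim that Theorems 3.6 and 3.7, or the growth in $t$ in Theorem 3.1, are sharp.

\section*{\S 4. The difference of the resolvents at the scale $h$}

\noindent\textbf{4.1. The first order approximation.} For $F\in L_2(\O;\C^n)$ put
$$
u=G_0F,\quad u'=\Pi\wt u,\quad P=Bu',\quad U=u'+\eps\Lambda^\eps P,\quad e_F=G_\eps F-U .
$$
The same objects for another function $\Phi$ are denoted by $v$, $v'$, $Q$, $V$, $e_\Phi$. Note that
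$$
BU=(B\Lambda+\1)^\eps P+\eps\sum_lb_l\Lambda^\eps\partial_lP,\qquad \|u-u'\|_{1,h}\ls\delta\|F\| .
\eqno(4.1)
$$
We introduce the quantities
$$
\sigma(F)=\eps^{1/2}\|h\nabla u\|_\partial+\delta\|F\|,\qquad
\sigma'(F)=\|wh^2\nabla^2\wt u\|+\|w\wt u\|+\|w\wt F\| .
$$
By (1.2) and (2.1),
$$
\|wh\nabla\wt u\|\ls\sigma(F)\ls\delta^{1/2}\|F\|,\qquad\sigma'(F)\ls\|F\|,
\eqno(4.2)
$$
$$
\sigma'(F)\ls\delta^{1/2}\|F\|_{1,h}\quad\text{if $\partial\O$ is smooth}.
\eqno(4.3)
$$
In the Dirichlet case we also have
$$
\|h\nabla U\|_{L_2(\O_\eps)}+\delta^{-1}\|U\|_{L_2(\O_\eps)}+\|\theta U\|_{1,h}\ls\sigma(F),
\qquad\O_\eps=\O\cap\{\rho<\eps\}.
\eqno(4.4)
$$
This follows from (2.2), the bound $\|u-u'\|\ls\delta^2\|F\|$, and the Friedrichs inequality
$\|u\|_{L_2(\O_\eps)}\ls\eps\|w\nabla\wt u\|$.

\hd{Lemma 4.1.} \textit{For $\eta\in\DD$ we have}
$$
q_\eps[e_F,\eta]=-h^2(f^\eps P,B\eta)+O(\delta\|F\|\|\eta\|_{1,h}).
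\eqno(4.5)
$$
\textit{Moreover, $\|e_F\|_{1,h}\ls\sigma(F)$.}

\hd{Proof.} Since $q_\eps[G_\eps F,\eta]=q_0[u,\eta]$, formula (4.1) gives
$$
q_\eps[e_F,\eta]=q_0[u-u',\eta]-h^2(f^\eps P,B\eta)
-\eps h^2\sum_l(g^\eps b_l\Lambda^\eps\partial_lP,B\eta)-\eps(\Lambda^\eps P,\eta).
$$
Now (4.5) follows from (4.1) and (2.2).

Let us show that $h^2|(f^\eps P,B\eta)|\ls\sigma(F)\|\eta\|_{1,h}$. Put $\eta_1=(I-\Pi)\wt\eta$, so that
$\eps^{-1}\|\eta_1\|+\|\nabla\eta_1\|\ls h^{-1}\|\eta\|_{1,h}$, and write
$$
\eta=\Pi\wt\eta+\theta\eta_1+(1-\theta)\eta_1 .
$$
For the first summand apply (2.3). The second is supported where $w\ge1/4$, and the weighted inequality (2.2) applies.
The third belongs to $H^1_0(\O)$, so we can integrate by parts. Since $B^*f=0$, we have
$B^*(f^\eps P)=-\sum_lb_l^*f^\eps\partial_lP$, and by (2.2) the contribution is $O(\delta\|F\|\|\eta\|_{1,h})$.

Thus $|q_\eps[e_F,\eta]|\ls\sigma(F)\|\eta\|_{1,h}$. In the Neumann case take $\eta=e_F$.
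In the Dirichlet case take $\eta=e_F+\theta U\in H^1_0$ and use (4.4). $\ \bullet$

\hd{4.2. The form of the operator $E$.}

\hd{Proposition 4.2.} $1^\circ$. \textit{We always have $\|E\|\ls\delta$.}

$2^\circ$. \textit{If $\mathcal N=0$, then for $F,\Phi\in H^1(\O;\C^n)$}
$$
|(EF,\Phi)|\ls[F][\Phi],\qquad\textit{where}\quad
[F]^2=\eps\|h\nabla G_0F\|_\partial^2+\delta^2\|F\|_{1,h}^2 .
\eqno(4.6)
$$

$3^\circ$. \textit{For the Neumann problem in a smooth domain,}
$$
(EF,\Phi)=q_\eps[e_F,e_\Phi]-h^2(\beta^\eps P,Q)-\eps h^2\cc[u,v]+O(\delta^2\|F\|_{1,h}\|\Phi\|_{1,h}).
\eqno(4.7)
$$

$4^\circ$. \textit{In case} (d), $|(EF,\Phi)|\ls\delta^2\|F\|_{1,h}\|\Phi\|_{1,h}$.

\hd{Proof.} In the Neumann case $U,V\in\DD$, and expanding $q_\eps[e_F,e_\Phi]$ we obtain
$$
(G_\eps F,\Phi)=q_\eps[e_F,e_\Phi]+(U,\Phi)+(F,V)-q_\eps[U,V].
\eqno(4.8)
$$
In the same way,
$$
(G_0F,\Phi)=q_0[u-u',v-v']+(u',\Phi)+(F,v')-q_0[u',v'].
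\eqno(4.9)
$$
In the Dirichlet case these identities hold with $U,V,u',v'$ multiplied by $1-\theta$.
Estimate (4.4) is also true for $u'$ in place of $U$. Hence in that case (4.8) and (4.9) hold as written,
up to an error $O(\sigma(F)\sigma(\Phi))$. This error is admissible in $1^\circ$ and $2^\circ$, and we omit it.

Subtract (4.9) from (4.8), and use (4.1) and (2.2). We get
$$
(EF,\Phi)=q_\eps[e_F,e_\Phi]-h^2(\beta^\eps P,Q)-\eps h^2\cc[u',v']
+I(F,\Phi)+\overline{I(\Phi,F)}+O(\delta^2\|F\|\|\Phi\|),
\eqno(4.10)
$$
$$
I(F,\Phi)=\eps(\Lambda^\eps P,\Phi-v')-\eps h^2\sum_l\bigl((\wt g^{\,*}b_l\Lambda-c_l)^\eps\partial_lP,Q\bigr).
$$
By Lemma 4.1 and (2.3), the first two terms in (4.10) are $O(\sigma(F)\sigma(\Phi))$.
By (1.2) and (2.2), the remaining terms are $O(\delta\|F\|\|\Phi\|)$. With (4.2) this proves $1^\circ$.

The periodic factors in $I$ have zero mean. Writing $\Phi-v'=\Pi(\wt\Phi-\wt v)+(I-\Pi)\wt\Phi$
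and applying Lemma 2.2, we obtain
$$
|I(F,\Phi)|\ls\delta\sigma(F)\sigma'(\Phi)+\delta\sigma'(F)\sigma(\Phi)+\delta^2\|F\|\|\Phi\|_{1,h}.
\eqno(4.11)
$$
By (4.2) this is $O([F][\Phi])$. The trace inequality at the scale $\eps$ gives
$\eps^{1/2}\|h\nabla(u-u')\|_\partial\ls\delta\|F\|$. So, if $\mathcal N=0$, Lemma 2.3 yields
$\eps h^2|\cc[u',v']|\ls\sigma(F)\sigma(\Phi)$. This proves $2^\circ$.

If $\partial\O$ is smooth, then by (4.2) and (4.3) the right-hand side of (4.11) is
$O(\delta^2\|F\|_{1,h}\|\Phi\|_{1,h})$. Also, by (1.2),
$$
\|u-u'\|_{2,h}\ls\delta\|F\|_{1,h},\qquad\|h(Bu-P)\|\ls\delta^2\|F\|_{1,h}.
\eqno(4.12)
$$
Hence $\cc[u',v']$ can be replaced by $\cc[u,v]$, and $3^\circ$ follows.

In case (d) we have $f=0$ by (1.1). Then $c_l=0$, and $\|e_F\|_{1,h}\ls\delta\|F\|$ by (4.5).
Next, $\beta=g^0B\Lambda$. Put $Y=\eps\Lambda^\eps P\in\DD$. Since $h^2a_0[Y,v]=(Y,\Phi-v)$, we have
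$$
h^2(\beta^\eps P,Q)=(Y,\Phi-v)+h^2(g^0BY,Q-Bv)-\eps h^2\sum_l(g^0b_l\Lambda^\eps\partial_lP,Q).
$$
The first and the last terms are estimated as in (4.11). For the middle one use $\|hBY\|\ls\|F\|$ and (4.12).
Now (4.7) implies $4^\circ$. $\ \bullet$

\hd{4.3. Spectral clusters of the perturbed operator.}
We unify the notation. In cases (b) and (c), the norm $[F]$ is given by (4.6), and $\kk_0$ by (2.4).
In case (a) we put $[F]=\delta^{1/2}\|F\|$, in case (d) we put $[F]=\delta\|F\|_{1,h}$, and in both $\kk_0=1$.
In all four cases $[\,\cdot\,]$ is a Hilbert norm on $H^1(\O;\C^n)$, we have $h\ls\kk_0$, and
$$
|(EF,\Phi)|\ls[F][\Phi].
\eqno(4.13)
$$
We also put $\mu^2=h\,\ee(1/h)$. Thus $\mu^2=\delta$ in case (a), $\mu^2=\delta\kk_0^\alpha+\delta^2$
in cases (b) and (c), and $\mu^2=\delta^2$ in case (d).

\hd{Lemma 4.3.} \textit{Fix $\zeta_0>0$. For $\zeta\in[\zeta_0,1]$, $\vartheta\in[0,1]$ and $\Phi\in H^1(\O;\C^n)$,}
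$$
[\Phi]\ls\mu\bigl(\|\Phi\|_{1,h}+\kk_0^{-1}\|(G_0+\vartheta E-\zeta)\Phi\|\bigr).
\eqno(4.14)
$$

\hd{Proof.} In cases (a) and (d) there is nothing to prove. In cases (b) and (c) put
$\kk=\kk_0+(K\delta)^{1/\alpha}$, where the constant $K\ge1$ is chosen below. Then $\delta\le\kk^\alpha/K$ and
$\delta\kk^\alpha\le K\mu^2$. If $\kk>\zeta_0/2$, then (4.14) follows from the bound
$$
[\Phi]\ls\delta^{1/2}\|\Phi\|+\delta\|\Phi\|_{1,h}.
\eqno(4.15)
$$
Otherwise put $r_j=2^j\kk$ for $j\ge1$, and let $J\ge0$ be the largest integer with $2^J\kk\le\zeta_0/2$.
Write $\Phi=\Phi_0+\dots+\Phi_J+\Phi_*$, where the summands are the spectral components of $\Phi$
on which $|G_0-\zeta|$ lies in $[0,\kk]$, in $(r_j/2,r_j]$ for $1\le j\le J$, and in $(2^J\kk,\infty)$, respectively.

Let $\kk\le r\le\zeta_0/2$, and let $F$ belong to the spectral subspace $\{|G_0-\zeta|\le r\}$.
Then $\|F\|_{1,h}\ls\|F\|$, and Lemma 2.4, applied to $G_0F$ with $\lambda=\zeta^{-1}-1$, gives
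$$
[F]\ls(\delta r^\alpha)^{1/2}\|F\| .
\eqno(4.16)
$$
Put $y=(G_0+\vartheta E-\zeta)\Phi$, so that $(G_0-\zeta)\Phi=y-\vartheta E\Phi$. By (4.13) and (4.16),
$$
r_j\|\Phi_j\|\ls\|y\|+(\delta r_j^\alpha)^{1/2}[\Phi],\qquad1\le j\le J .
$$
Also $\|\Phi_*\|\ls\|y\|+\delta\|\Phi\|$ and $\|\Phi_*\|_{1,h}\ls\|\Phi\|_{1,h}$.
Apply (4.16) to $\Phi_0,\dots,\Phi_J$ and (4.15) to $\Phi_*$, and add the results. We obtain
$$
[\Phi]\le C(\delta\kk^\alpha)^{1/2}\bigl(\|\Phi\|_{1,h}+\kk^{-1}\|y\|\bigr)+C\delta\sum_{j=1}^Jr_j^{\alpha-1}\,[\Phi],
$$
with $C$ independent of $K$. The quantity $\delta\sum r_j^{\alpha-1}$ is $O(\delta\kk^{-1/2})$ if $\alpha=1/2$,
and is $O(\delta\log(1/\kk))$ if $\alpha=1$. In both cases it is $O(1/K)$.
For large $K$ the last term is absorbed by the left-hand side, and (4.14) follows. $\ \bullet$

\section*{\S 5. Proof of the upper estimates}

\noindent\textbf{5.1. One dyadic block.}

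\hd{Lemma 5.1.} \textit{Let $L=L_0$ or $L=L_\eps$, and let $\Phi\in\Ran\1_{[1/2,4]}(hL)$. Then}
$$
\int_{-T}^T[e^{-itL}\Phi]^2dt\ls(1+T)\mu^2\|\Phi\|^2,\qquad T>0 .
$$

\hd{Proof.} Suppose first that the spectral support of $\Phi$ with respect to $L$ lies in an interval of length $2$.
Then $\|((h^2L^2+I)^{-1}-\zeta)\Phi\|\ls h\|\Phi\|$ for some $\zeta\ge1/17$, and Lemma 4.3 gives $[\Phi]\ls\mu\|\Phi\|$.

Now take $\chi\in C_0^\infty(-1,1)$ such that the function $\check\chi(t)=\int e^{itr}\chi(r)\,dr$ satisfies
$|\check\chi|\ge1$ on $[0,1]$. We have $\check\chi(t)e^{-itL}\Phi=\int e^{-itr}\chi(L-r)\Phi\,dr$.
By the Plancherel theorem,
$$
\int_0^1[e^{-itL}\Phi]^2dt\le2\pi\int_\R[\chi(L-r)\Phi]^2dr\ls\mu^2\int_\R\|\chi(L-r)\Phi\|^2dr\ls\mu^2\|\Phi\|^2 .
$$
The same bound holds on every time interval of length one. $\ \bullet$

\smallskip
Fix $\varphi\in C_0^\infty(1/2,4)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[1,2]$.
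Put $\mathcal W(t)=e^{-itL_\eps}-e^{-itL_0}$.

\hd{Lemma 5.2.} \textit{Let $0<h\le h_0$ and $\phi\in\Ran\1_{[1,2]}(hL_0)$. Then}
$$
\|(I-\varphi(hL_\eps))\mathcal W(t)\phi\|\ls\eps h^{-1}\|\phi\|,
\eqno(5.1)
$$
$$
\|\varphi(hL_\eps)\mathcal W(t)\phi\|\ls(1+|t|)\min\{1,\ee(1/h)\}\|\phi\| .
\eqno(5.2)
$$

\hd{Proof.} Since $\|\mathcal W(t)\|\le2$, we may assume that $\eps\le h$.
We have $\varphi(hL_\eps)=\varphi_1(G_\eps)$ and $\varphi(hL_0)=\varphi_1(G_0)$ with $\varphi_1\in C_0^\infty(0,1)$.
Represent $\varphi_1$ by its Fourier integral and use $\|e^{irG_\eps}-e^{irG_0}\|\le|r|\|E\|$.
This gives $\|\varphi(hL_\eps)-\varphi(hL_0)\|\ls\delta$, and (5.1) follows because $\varphi(hL_0)\phi=\phi$.

If $hL_0F=xF$ and $hL_\eps\Phi=y\Phi$ with $x,y>0$, then
$$
(EF,\Phi)=\frac{(x-y)(x+y)}{(1+x^2)(1+y^2)}(F,\Phi).
$$
Put $p_r(x)=(1+x^2)e^{-rx}$. By linearity, for all $F\in\Ran\1_{[1/2,4]}(hL_0)$ and
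$\Phi\in\Ran\1_{[1/2,4]}(hL_\eps)$ we obtain
$$
(L_0F,\Phi)-(F,L_\eps\Phi)=h^{-1}\int_0^\infty\bigl(E\,p_r(hL_0)F,\,p_r(hL_\eps)\Phi\bigr)dr .
$$
We use this to compute the time derivative of $(e^{-itL_0}\phi,e^{-itL_\eps}\Phi)$.
By (4.13), the Cauchy inequality and Lemma 5.1,
$$
\begin{aligned}
|(\mathcal W(t)\phi,e^{-itL_\eps}\Phi)|
&\ls h^{-1}\int_0^\infty\!\!\int_{-|t|}^{|t|}[e^{-it'L_0}p_r(hL_0)\phi]\,[e^{-it'L_\eps}p_r(hL_\eps)\Phi]\,dt'\,dr\\
&\ls(1+|t|)h^{-1}\mu^2\|\phi\|\|\Phi\| .
\end{aligned}
$$
Since $h^{-1}\mu^2=\ee(1/h)$, this proves (5.2). $\ \bullet$

\hd{5.2. Proof of Theorem 3.1.}
On $Z$ the two evolutions coincide, so we work in $Z^\perp$. Put $h_j=2^{-j}h_0$ and
$\phi_j=\1_{[1,2)}(h_jL_0)\phi$, $j\ge0$. Summing (5.1) and (5.2) over $h_j^{-1}\le\omega$, we get (3.3).

Since $\min\{1,\eps^2\omega^3\}\le\eps\omega^{3/2}$, in all cases $\min\{1,\ee(\omega)\}\ls\eps\omega^s$ for
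$\omega\ge h_0^{-1}$. The vectors $\varphi(h_jL_\eps)\mathcal W(t)\phi_j$ whose indices differ by at least three
are orthogonal. Hence
$$
\|\mathcal W(t)\phi\|\ls(1+|t|)\eps\Bigl(\sum_jh_j^{-2s}\|\phi_j\|^2\Bigr)^{1/2}+\eps\sum_jh_j^{-1}\|\phi_j\| .
$$
As $s>1$, this proves (3.2).

For (3.1) it remains to estimate the operator
$$
L_\eps^{-1}\sin tL_\eps-L_0^{-1}\sin tL_0=(\sin tL_\eps-\sin tL_0)L_0^{-1}+(\sin tL_\eps)(L_\eps^{-1}-L_0^{-1}).
$$
The first term is covered by (3.2). For the second we use the formula
$L_\eps^{-1}-L_0^{-1}=\frac2\pi\int_0^\infty\RR(-r^2)\,dr$ and the identity
$$
\RR(\lambda)=(\A_\eps-\lambda')(\A_\eps-\lambda)^{-1}\,\RR(\lambda')\,(\A^0-\lambda')(\A^0-\lambda)^{-1}.
\eqno(5.3)
$$
By Proposition 4.2($1^\circ$), and trivially if $\eps r>1$,
$$
\|\RR(-r^2)\|\ls\eps/r,\qquad r\ge1 .
\eqno(5.4)
$$
Taking $\lambda'=-1$ in (5.3), we see that $\RR(-r^2)=O(\eps)$ on $Z^\perp$ for $r\le1$.
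Taking $\lambda'=-\omega^2$, we see that $\|\RR(-r^2)\P_\omega\|\ls\eps\omega r^{-2}$ for $r\ge\omega\ge1$.
Therefore $(L_\eps^{-1}-L_0^{-1})\P_\omega=O(\eps\log2\omega)$ on $Z^\perp$.
Summation over dyadic blocks gives $\|(L_\eps^{-1}-L_0^{-1})\psi\|\ls\eps\|\psi\|_{\H^{s-1}}$. $\ \bullet$

\hd{5.3. The upper estimate in Theorem 3.5.} For $\mathrm{Im}\,z>0$ we have
$$
-iz\RR(z^2)=\int_0^\infty e^{izt}(\cos tL_\eps-\cos tL_0)\,dt .
\eqno(5.5)
$$
Let $z=\omega+i$. By (5.5) and (3.2), $\|\RR(z^2)\P_{2\omega}\|\ls\eps\omega^{s-1}$.
On $\Ran(I-\P_{2\omega})$ use (5.3) with $\lambda'=-\omega^2$. The three factors are $O(\omega)$,
$O(\eps/\omega)$ and $O(1)$, so that $\|\RR(z^2)(I-\P_{2\omega})\|\ls\eps$. $\ \bullet$

\hd{5.4. Proof of Theorem 3.6.}
The forms $a_\eps$ and $a_0$ are equivalent, so $\lambda_{\eps,j}\asymp\lambda_{0,j}$.
Hence we may assume that $\lambda_{0,j}>0$ and $h:=\lambda_{0,j}^{-1/2}\ge\eps$.

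Let $\zeta(\vartheta)$ be the $j$-th largest eigenvalue of the compact operator
$G_0+\vartheta E=(1-\vartheta)G_0+\vartheta G_\eps$. Since $G_\eps\ge cG_0$, we have
$\zeta_0\le\zeta(\vartheta)\le1$ with a fixed $\zeta_0>0$. By analytic perturbation theory, $\zeta(\vartheta)$
is continuous and piecewise analytic, and its derivative equals $(E\Phi,\Phi)$ for some normalized eigenvector $\Phi$.
The eigenvalue equation and (1.2) give $\|\Phi\|_{1,h}\ls1$. By (4.13) and Lemma 4.3, $|(E\Phi,\Phi)|\ls\mu^2$.
Thus $|(1+h^2\lambda_{\eps,j})^{-1}-1/2|\ls\mu^2$, and so
$|\lambda_{\eps,j}-\lambda_{0,j}|\ls h^{-2}\mu^2$. $\ \bullet$

\hd{5.5. Proof of Theorem 3.7.}
By Lemma 2.2, the operators $J_\eps u=u+\eps\Lambda^\eps\Pi B\wt u$ are uniformly bounded in $H^1(\O;\C^n)$. We have
$$
u_\eps-J_\eps u_0=L_\eps^{-1}(\sin tL_\eps-\sin tL_0)\psi+(L_\eps^{-1}-J_\eps L_0^{-1})(\sin tL_0)\psi .
$$
The operators $L_\eps^{-1}:Z^\perp\to H^1$ are uniformly bounded. So the required estimate for the first term
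follows by interpolation between (3.2) and $\|\mathcal W(t)\|\le2$. Since $s/2>1/2$, for the second term
it suffices to show that
$$
\|(L_\eps^{-1}-J_\eps L_0^{-1})\phi\|_{H^1}\ls(\eps/h)^{1/2}\|\phi\|,\qquad\phi\in\Ran\1_{[1,2]}(hL_0).
\eqno(5.6)
$$
This is clear for $h<\eps$. For $h\ge\eps$ put $F=G_0^{-1}L_0^{-1}\phi$, so that $\|F\|\ls h\|\phi\|$.
By Lemma 4.1, (4.1) and (4.2),
$$
\|G_\eps F-J_\eps L_0^{-1}\phi\|_{H^1}\ls h^{-1}\delta^{1/2}\|F\| .
$$
Next, $\|L_\eps^{-1}\phi-G_\eps F\|_{H^1}\ls\|(L_0G_0-L_\eps G_\eps)F\|$.
Here $hL_\eps G_\eps=(G_\eps-G_\eps^2)^{1/2}$, and similarly for $G_0$. By the inequality
$\|A_1^{1/2}-A_2^{1/2}\|\le\|A_1-A_2\|^{1/2}$ for nonnegative operators, this term is also
$O(h^{-1}\delta^{1/2}\|F\|)$. This proves (5.6). $\ \bullet$

\section*{\S 6. Proof of the lower estimates}

In this section we consider the Neumann problem in a smooth domain.

\hd{6.1. The energy of the boundary layer.}
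We call a unit vector \textit{irrational} if it is not parallel to any nonzero vector of $\wt\Gamma$.

\hd{Lemma 6.1.} \textit{Suppose that the normal $\nu_0$ at a point $x_0\in\partial\O$ is irrational.
Let $0\ne k\in\wt\Gamma$ and $M=b(\nu_0)^*f_k$. There exists $c_*>0$ with the following property.
For every $\gamma>0$ there are a neighborhood $\mathcal U$ of $x_0$ and a constant $C_\gamma$ such that}
$$
(EF,F)\ge\eps h^2\bigl(c_*\|MBu\|_\partial^2-\gamma\|\nabla u\|_\partial^2-\cc[u,u]\bigr)-C_\gamma\delta^2\|u\|_{3,h}^2
\eqno(6.1)
$$
\textit{whenever $u=G_0F$ belongs to $H^3(\O;\C^n)$ and is supported in $\mathcal U$.}

\hd{Proof.} Assume that $\|u\|_{3,h}=1$; then $\|F\|_{1,h}\ls1$. Put
$$
X^2=\eps\|h\nabla u\|_\partial^2+\delta^2,\qquad X_M^2=\eps\|hMBu\|_\partial^2+\delta^2 .
$$
Thus $X_M+\sigma(F)\ls X\ls1$. Let $\gamma'>0$ be small. Below, $O(\cdot)$ and $C$ do not depend on $\gamma'$,
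while $O'(\cdot)$ and $C'$ may depend on it.

Choose a trigonometric polynomial $\beta'$ with zero mean such that $\|\beta-\beta'\|_{L_1}\le\gamma'$.
Choose a partial sum $f'$ of the Fourier series of $f$ that contains the $k$-th term and satisfies
$\|f-f'\|_{L_2}\le\gamma'$. Note that $B^*f'=0$. Take $\mathcal U$ so small that on
$\overline{\mathcal U}\cap\partial\O$ we have $|\nu-\nu_0|\le\gamma'$, and $\nu$ is not parallel to any nonzero
frequency $p$ of $\beta'$ or of $e^{-ik\cdot x}f'$. For such $p$, and for $\psi$ supported in $\mathcal U$,
$$
\eps\Bigl|\int_{\partial\O}e^{ip\cdot x/\eps}\psi\,dS\Bigr|+\Bigl|\int_\O e^{ip\cdot x/\eps}\psi\,dx\Bigr|
\le C'\eps^2\|\psi\|_{W^{2,1}(\O)} .
\eqno(6.2)
$$
Indeed, in the first integral we integrate by parts along the tangential component of $p$, and use the trace theorem
for $W^{1,1}$. In the second we integrate by parts twice in the direction $p$; the only term of order $\eps$ is a
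boundary integral of the first kind. If $\psi$ is a fixed smooth function times a product of components of
$h\nabla u$ and $h\nabla\bar u$, then the right-hand side of (6.2) is $O'(\delta^2)$.

By (2.3) applied to $\beta-\beta'$, and then by (4.12) and (6.2),
$$
h^2(\beta^\eps P,P)=O(\gamma'X^2)+O'(\delta^2).
\eqno(6.3)
$$

It remains to bound $q_\eps[e_F,e_F]$ from below. We use the test function
$$
\eta=\eps\,\theta\,e^{ik\cdot x/\eps}MBu .
$$
By Lemma 2.1, $\|\eta\|_{1,h}\le CX_M$ and $\|\eta\|\le C\delta X_M$. Since $\eta$ is supported in $\{\rho\le\eps\}$,
relations (4.5), (2.2) and (4.12) give
$$
-q_\eps[e_F,\eta]=h^2((f')^\eps Bu,B\eta)+O(\gamma'X^2)+O'(\delta X_M).
$$
Integrate by parts. Since $B^*f'=0$, the volume term is $O'(\|h^2\nabla^2u\|\|\eta\|)=O'(\delta X_M)$.
The boundary term is
$$
\eps h^2\int_{\partial\O}\bigl\langle b(\nu)^*e^{-ik\cdot x/\eps}(f')^\eps Bu,\,MBu\bigr\rangle\,dS .
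$$
By (6.2), all Fourier modes of $f'$ except the $k$-th contribute $O'(\delta^2)$.
The $k$-th mode contributes $\eps\|hMBu\|_\partial^2+O(\gamma'X^2)$. By the Cauchy inequality,
$$
-\Re q_\eps[e_F,\eta]\ge\tfrac12X_M^2-C\gamma'X^2-C'\delta^2 .
$$
For every $c>0$ we have $q_\eps[e_F,e_F]\ge-2c\,\Re q_\eps[e_F,\eta]-c^2q_\eps[\eta,\eta]$.
Since $q_\eps[\eta,\eta]\le CX_M^2$, a small $c$ independent of $\gamma'$ gives
$$
q_\eps[e_F,e_F]\ge\tfrac c2X_M^2-C\gamma'X^2-C'\delta^2 .
$$
Together with (4.7) and (6.3), this yields (6.1) with $c_*=c/2$, if $\gamma'$ is small enough. $\ \bullet$

\hd{6.2. Waves concentrated at the boundary.}

\hd{Proposition 6.2.} \textit{Under the assumptions of Theorem} 3.3 \textit{there is a family of functions
$u_h\in\Dom\A^0\cap H^3(\O;\C^n)$ such that, for all small $h$, all $\eps\le h$, and $F_h=G_0^{-1}u_h$,}
$$
\|u_h\|_{3,h}\ls1,\qquad\|(h^2\A^0-I)u_h\|\ls h,
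\eqno(6.4)
$$
$$
(EF_h,F_h)\ge c\eps h^{1-s}-C\delta^2,\qquad c>0 .
\eqno(6.5)
$$

\hd{Proof.} We use the coordinates $x=y-\rho\nu(y)$. Below, $\chi(y)$ is a smooth real cut-off function on
$\partial\O$ with $\chi(x_0)=1$, and $\chi_1(\rho)$ is a cut-off function equal to $1$ near zero.
Their supports are small and do not depend on $h$. We denote by $\mathfrak B[u]$ the expression in parentheses in (6.1).
It suffices to arrange (6.4) and to show that $h^{1+s}\mathfrak B[u_h]$ has a positive limit as $h\to0$.

\smallskip
$1^\circ$. \textit{Whispering gallery waves.} A linear change of variables makes $g^0=\1$, so that $\A^0=-\Delta$.
By (1.1), $f_k\ne0$ for some $k\ne0$. The equation $B^*f=0$ gives $k^{T}f_k=0$, so $f_k$ is not a multiple of $\1$.
Hence almost every unit vector $\nu_0$ has the following properties: it is irrational; it is not an eigenvector of
$f_k^T$; and (by Sard's theorem) both $\nu_0$ and $-\nu_0$ are regular values of the Gauss map of $\partial\O$.

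Fix such a vector $\nu_0$ and a real unit vector $p\perp\nu_0$ with $\nu_0^Tf_kp\ne0$.
The form $\mathfrak l$ of Lemma 2.3 is linear in $\nu$. Replacing $\nu_0$ by $-\nu_0$ if necessary, we may assume that
$$
\Re\mathfrak l(\nu_0;p,p)\le0 .
\eqno(6.6)
$$
Let $x_0$ be a point of maximum of $x\cdot\nu_0$ on $\overline\O$. Then $\nu(x_0)=\nu_0$. The second fundamental
form $\mathrm{II}$ at $x_0$ is nonnegative and nondegenerate, hence positive.

Near $x_0$ on $\partial\O$, choose a smooth real solution of the eikonal equation $|\nabla_y\Theta_0|=1$ with
$\nabla_y\Theta_0(x_0)=p$. Put $a(y)=(2\,\mathrm{II}_y(\nabla_y\Theta_0))^{1/3}>0$. Let $-z_0$ be a zero of the derivative
of the Airy function $\mathrm{Ai}$, and let $\Theta_1$ be a local real solution of the equation
$2\nabla_y\Theta_0\cdot\nabla_y\Theta_1=-z_0a^2$. Put
$$
u_h=h^{-1/3}\chi(y)\chi_1(\rho)\,e^{i(\Theta_0+h^{2/3}\Theta_1)/h}\,\mathrm{Ai}(a(y)\tau-z_0),\qquad\tau=h^{-2/3}\rho .
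$$
This function satisfies the Neumann condition, and $\|u_h\|_{3,h}\ls1$.

The operator $-\Delta$ is the sum of $-\partial_\rho^2$, first order terms, and a tangential operator with principal
symbol $|\xi|^2+2\rho\,\mathrm{II}_y(\xi)+O(\rho^2|\xi|^2)$. So in $(-h^2\Delta-1)u_h$ the terms of order $1$ cancel.
The terms of order $h^{2/3}$ contain the factor
$$
(-\partial_\tau^2+a^3\tau-z_0a^2)\,\mathrm{Ai}(a\tau-z_0)=0 .
$$
The Airy function decays rapidly, so all other terms are $O(h)$ in $L_2(\O)$. This proves (6.4).

On $\partial\O$, up to a factor of modulus one,
$h\nabla u_h=h^{-1/3}\mathrm{Ai}(-z_0)(\chi\nabla_y\Theta_0+O(h^{2/3}))$. By Lemma 2.3,
$$
h^{8/3}\mathfrak B[u_h]\to\mathrm{Ai}(-z_0)^2\int_{\partial\O}\chi^2
\bigl(c_*|M\nabla_y\Theta_0|^2-\gamma-\Re\mathfrak l(\nu;\nabla_y\Theta_0,\nabla_y\Theta_0)\bigr)dS .
$$
Here $Mp=\nu_0^Tf_kp\ne0$. Take $\gamma=c_*|Mp|^2/2$. By (6.6), the integrand is positive at $x_0$.
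If the supports of $\chi$ and $\chi_1$ are small enough, then Lemma 6.1 applies and the limit is positive.

\smallskip
$2^\circ$. \textit{Rayleigh waves.} Denote the eigenvalue in Condition 3.2 by $\lambda_R(\nu,\xi)$.
It is simple and isolated, so it depends smoothly on $(\nu,\xi)$ near the given pair, together with a normalized
eigenfunction $\psi$. Below the essential spectrum the corresponding ordinary differential system has no
purely oscillating solutions. Hence $\psi$ and all its derivatives in $\tau,\nu,\xi$ decay exponentially.
In particular, Condition 3.2 is stable under small changes of $(\nu,\xi)$. By scaling, $\lambda_R$ is homogeneous of
degree two in $\xi$.

We can therefore choose $\nu_0$, $\xi_0$ and $k\ne0$ so that $\nu_0$ is irrational, $\lambda_R(\nu_0,\xi_0)=1$, and
$M\Psi(0)\ne0$. Put
$$
\mathfrak m(\nu,\xi)=2\Re\sum_l\int_0^\infty\langle c_l(i\xi_l-\nu_l\partial_\tau)\Psi,\Psi\rangle\,d\tau .
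$$
Under the substitution $(\nu,\xi)\mapsto(-\nu,-\xi)$, the operator on $\R_+$ and the function $\psi$ do not change,
while $\Psi$ and $\mathfrak m$ change sign. So we may assume that $\mathfrak m(\nu_0,\xi_0)\le0$.
Let $x_0$ be a boundary point with $\nu(x_0)=\nu_0$.

By homogeneity, $\nabla_\xi\lambda_R\ne0$. Hence the eikonal equation $\lambda_R(\nu(y),\nabla_y\Theta)=1$ has a
smooth real solution near $x_0$ with $\nabla_y\Theta(x_0)=\xi_0$. Let $\psi(y,\tau)$, $\Psi(y,\tau)$ and $\mathfrak m(y)$
correspond to the pair $(\nu(y),\nabla_y\Theta(y))$. Put
$$
u_h=h^{-1/2}\chi_1(\rho)\,e^{i\Theta/h}\bigl(\chi(y)\psi(y,\tau)+h\tau e^{-\tau}\psi_1(y)\bigr),\qquad\tau=\rho/h,
$$
$$
\psi_1=(b(\nu)^*g^0b(\nu))^{-1}b(\nu)^*g^0\,b(\nabla_y)\bigl(\chi\psi(\cdot,0)\bigr).
$$
On $\partial\O$ we have
$$
hBu_h=h^{-1/2}e^{i\Theta/h}\bigl(\chi\Psi(\cdot,0)+h\,b(\nabla_y)(\chi\psi(\cdot,0))-h\,b(\nu)\psi_1\bigr).
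$$
The natural boundary condition for $\psi$ is $b(\nu)^*g^0\Psi(y,0)=0$. Hence $b(\nu)^*g^0Bu_h=0$ on $\partial\O$,
that is, $u_h\in\Dom\A^0$.

On the amplitude of $u_h$, the operator $h\nabla$ acts as $i\nabla_y\Theta-\nu\partial_\tau$, up to $h$ times an
exponentially decaying amplitude. Together with the eigenvalue equation for $\psi$, this gives (6.4). It also gives
$$
h^3\mathfrak B[u_h]\to\int_{\partial\O}\chi^2
\bigl(c_*|M\Psi(y,0)|^2-\gamma|(i\nabla_y\Theta-\nu\partial_\tau)\otimes\psi(y,0)|^2-\mathfrak m(y)\bigr)dS .
$$
For small $\gamma$ the integrand is positive at $x_0$, and we conclude as in $1^\circ$. $\ \bullet$

\hd{6.3. Completion of the proof of Theorems 3.3 and 3.5.}
The upper estimates in (3.4) and (3.5) follow from (3.2), the bound $\|\mathcal W(t)\|\le2$, and interpolation.

For the lower estimates we use the notation of Subsection 4.3, for case (b) if $s=5/3$ and for case (a) if $s=2$.
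Let $K\ge1$. Assume that $hK\le c_1$ and $\eps h^{-s}\le c_1$, where $c_1\le1$ is a small constant.
Neither $c_1$ nor the other constants below depend on $K$. We have
$$
\delta^2\le h^{2s-3}\cdot\eps h^{1-s},\qquad\mu^2\asymp\eps h^{1-s}.
$$
Since $s>3/2$, the quantities $\delta^2$ and $\eps$ are small compared with $\mu^2$.

Put $F=\1_{[1/2,2]}(hL_0)F_h$. By (6.4), we have $\|F\|\ls1$, $\|F-F_h\|\ls h$ and $\|(G_0-\frac12)F\|\ls h$.
Since $\|E\|\ls\delta$, replacing $F_h$ by $F$ changes the left-hand side of (6.5) by $O(\eps)$.
Hence, using also Lemma 4.3,
$$
(EF,F)\ge c\mu^2,\qquad[F]\ls\mu .
\eqno(6.7)
$$
Let $z=h^{-1}+iK$ and $\zeta=(1+h^2z^2)^{-1}$. Then $|\zeta-\frac12|\asymp|\mathrm{Im}\,\zeta|\asymp hK$. From the identity
$(\A_\eps-z^2)^{-1}=-h^2\zeta-h^2\zeta^2(G_\eps-\zeta)^{-1}$ and its analog for $\A^0$ we get
$\RR(z^2)=h^2\zeta^2(G_\eps-\zeta)^{-1}E(G_0-\zeta)^{-1}$. Therefore
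$$
\bigl(\RR(z^2)(G_0-\zeta)F,\,(G_0-\bar\zeta)F\bigr)
=h^2\zeta^2\Bigl((EF,F)-\bigl((G_\eps-\zeta)^{-1}EF,EF\bigr)\Bigr).
\eqno(6.8)
$$

Let us estimate the last inner product. Divide $[1/4,3/4]$ into equal intervals of length comparable with $\kk_0$.
By Lemma 4.3, $[\Phi]\ls\mu\|\Phi\|$ on the spectral subspace of $G_\eps$ for each of these intervals.
By (4.13) and (6.7), the projection of $EF$ to such a subspace is $O(\mu^2)$.
On the whole real line $|x-\zeta|\ge ch$. On the $j$-th interval from $\Re\zeta$, $|j|\ge2$, we have
$|x-\zeta|\ge c|j|\kk_0$. Outside $[1/4,3/4]$ we have $|x-\zeta|\ge c$, and there we use $\|EF\|\ls\delta$.
Since $\kk_0\ge h^{2/3}$, it follows that
$$
\bigl|\bigl((G_\eps-\zeta)^{-1}EF,EF\bigr)\bigr|\ls\mu^4\bigl(h^{-1}+\kk_0^{-1}\log(2/h)\bigr)+\delta^2
\ls\mu^2\bigl(\eps h^{-s}+h^{2s-3}\bigr).
$$
So, for small $c_1$, the modulus of (6.8) is at least $ch^2\mu^2$. The vectors $(G_0-\zeta)F$ and $(G_0-\bar\zeta)F$
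lie in $\Ran\P_{2/h}$ and are $O(hK)$. Consequently,
$$
\|\RR((h^{-1}+iK)^2)\P_{2/h}\|\ge cK^{-2}\eps h^{1-s}.
\eqno(6.9)
$$
For $K=1$ this is the lower estimate in Theorem 3.5.

Now put $\mathcal E(t)=\|(\cos tL_\eps-\cos tL_0)\P_{2/h}\|$. By (3.2), $\mathcal E(t)\le C(1+|t|)\eps h^{-s}$.
From (5.5) and (6.9) we obtain
$$
cK^{-2}\eps h^{-s}\le\int_0^\infty e^{-Kt}\mathcal E(t)\,dt
\le\sup_{0\le t\le T}\mathcal E(t)+C\eps h^{-s}\int_T^\infty(1+t)e^{-Kt}dt .
$$
Fix $K=K(T)$ so large that the last term is at most half of the left-hand side. Then
$$
\sup_{0\le t\le T}\mathcal E(t)\ge c(T)\,\eps h^{-s}\qquad\text{if}\quad h\le c_1/K,\quad\eps h^{-s}\le c_1 .
$$
Given large $\omega$ and small $\eps$, take $h^{-1}=\min\{\omega/2,(c_1/\eps)^{1/s}\}$. This proves (3.4).
Finally, $\|\P_\omega\|_{L_2\to\H^r}\le(1+\omega)^r$. Applying (3.4) with $\omega=\eps^{-1/s}$ if $r\le s$,
and with $\omega=\omega_0$ if $r>s$, we get the lower estimate in (3.5). $\ \bullet$

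\hd{6.4. Special case: proof of Proposition 3.4.}
The necessity follows from (1.1). To prove sufficiency, identify $\C^m$ with the space of complex symmetric
$(d\times d)$-matrices; then $b(\nu)^*S=S\nu$.

For an isotropic tensor $g^0$ and any $\nu$ and $0\ne\xi\perp\nu$, the classical Rayleigh wave (see [LaLi, \S 24]) gives
a simple positive eigenvalue below the essential spectrum. Its displacement lies in the plane of $\xi$ and $\nu$,
and at the surface the component along $\xi$ is nonzero. So the tangential block of the strain $\Psi(0)$ is a nonzero
multiple of $\xi\otimes\xi$. For fixed $\nu$, these blocks span the space $\mathcal S_\nu=\{S=S^T:\ S\nu=0\}$.
The stress $g^0\Psi(0)$ belongs to $\mathcal S_\nu$. The map taking $S\in\mathcal S_\nu$ to the tangential block of
$(g^0)^{-1}S$ is positive definite on $\mathcal S_\nu$, hence bijective.
Therefore the stresses $g^0\Psi(0)$ also span $\mathcal S_\nu$.

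Suppose that Condition 3.2 fails. For $0\ne k\in\wt\Gamma$ and $0\ne p\in\R^d$ put $S(p)=f_k(g^0)^{-1}(p\otimes p)$.
By the above, $S(p)\nu=0$ for all $\nu\perp p$. Hence the symmetric matrix $S(p)$ is a multiple of $p\otimes p$.
The equation $B^*f=0$ gives $S(p)k=0$, so $S(p)=0$ whenever $p\cdot k\ne0$. The corresponding matrices $p\otimes p$
span all symmetric matrices, and thus $f_k=0$. Since $k$ is arbitrary, $f=0$ and $g^0=\underline g$. $\ \bullet$

\end{document}
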